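\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\wh}{\widehat}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}\ }

\begin{document}

\title[Fourier type depends on the group]{Fourier type depends on the group:\\ a two sided failure of the dyadic model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $1<p<2$ we construct a UMD space that satisfies the Hausdorff--Young inequality with exponent $p$ for the trigonometric system but not for the Walsh system, and another one with the opposite behaviour. More generally, we determine all pairs of locally compact abelian groups such that Fourier type $p$ with respect to the first implies Fourier type $p$ with respect to the second.
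\end{abstract}

\maketitle

\section{Introduction}

Harmonic analysis in Banach spaces relies on the principle that a classical operator and its dyadic model are bounded on the same spaces. The main instance is the theorem of \textsc{Burkholder} \cite{Bur} and \textsc{Bourgain} \cite{Bou83}: the norm $h_p$ of the Hilbert transform on $L^p(\R;X)$ is finite exactly when the UMD constant $m_p$ of $X$ is. The quantitative side of this theorem was clarified recently. \textsc{Domelevo}--\textsc{Petermichl} \cite{DP} found a dyadic shift whose norm $s_p$ satisfies
\[
h_p\le s_p\le 1.35\,h_p
\]
for every $X$, which reduced the conjectured linear relation between $h_p$ and $m_p$ to a dyadic question. \textsc{Lorist}--\textsc{van Neerven} \cite{LN} then disproved that conjecture in both directions. These results concern the size of the constants: $h_p$, $s_p$ and $m_p$ are always finite together.

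For the Fourier transform itself, even the qualitative principle was undecided. Let $1<p<2$ and $1/p+1/p'=1$. The space $X$ has \emph{Fourier type} $p$ if
\begin{equation}\label{eq:trig}
\Big\|\sum_n e^{int}x_n\Big\|_{L^{p'}(\T;X)}\le C\Big(\sum_n\|x_n\|^p\Big)^{1/p}
\end{equation}
for all finite sequences in $X$. The dyadic model uses the Walsh functions $w_n$, the finite products of independent sign tosses. The space has \emph{Walsh type} $p$ if
\begin{equation}\label{eq:walsh}
\Big\|\sum_n w_n x_n\Big\|_{L^{p'}([0,1);X)}\le C\Big(\sum_n\|x_n\|^p\Big)^{1/p}.
\end{equation}
It is an old problem whether these two properties coincide, and more generally whether Fourier type depends on the underlying infinite group; see \cite{GKKT,PW,HW}. To the best of our knowledge, neither implication had been decided for any $p\in(1,2)$.

In this paper we show that both implications fail, for every $p\in(1,2)$ and already among UMD spaces. We also solve the general problem. Fourier type $p$ for one group implies Fourier type $p$ for another exactly when an explicit condition on their torsion holds, and this condition does not involve $p$.

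\head{History of Fourier type.}
The notion is due to \textsc{Peetre} \cite{Pee} on the line and to \textsc{Milman} \cite{Mil} on general groups. At the two ends of the scale, \eqref{eq:trig} and \eqref{eq:walsh} agree. For $p=2$ each characterizes Hilbert spaces up to isomorphism, by \textsc{Kwapie\'n}'s theorem \cite{Kwa}. Each holds for some $p>1$ exactly when $X$ has nontrivial type, by \textsc{Bourgain} \cite{Bou82,Bou88}. For fixed $p$, the groups $\R$, $\Z$ and $\T$ give the same notion \cite{Kon}, and so do any group and its dual \cite{HL}. \textsc{Andersson} \cite{And} studied the passage to subgroups and quotients. The closest predecessor of our approach is the work of \textsc{Hinrichs}--\textsc{Wenzel} \cite{HW}, who related the comparison of the Walsh and trigonometric systems in scalar $L^p$ to counting additive relations.

\head{Why simulation fails.}
In \cite{DP}, sign tosses are simulated by square waves on independent circles. The shift acts only on the last toss of each martingale difference, so the simulation loses a constant only once. The Walsh transform acts on all tosses, and simulating them one at a time loses a constant for each. Behind this loss is an algebraic obstruction. The group $\Z_2^n\times\Z_2^n$ contains its diagonal, whereas approximate subgroups of $\Z\times\Z_2^n$ are close to product sets. Using the Balog--Szemer\'edi--Gowers theorem, we turn this fact into a Hausdorff--Young inequality for mixed norms outside the range given by Minkowski's inequality.

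\head{The choice of the space.}
The mixed norm inequality already separates the two notions for operators. Passing from operators to spaces is also a step in \cite{LN}, where it costs an unbounded factor. Here the cost must stay bounded. We glue $\ell^p$ to $L^{p'}$ by composing the logarithmic map of \textsc{Kalton}--\textsc{Peck} \cite{KP} with the Fourier transform of a finite group $H$. In the resulting space the Fourier transform of $H$ loses a factor $\log|H|$. For groups with little torsion in common with $H$, we differentiate the mixed norm inequality in the inner exponent, in the manner of \textsc{Rochberg}--\textsc{Weiss} \cite{RW}, and obtain a uniform bound.

\head{What remains open.}
For operators we show that the best exponent itself depends on the group. Our spaces fail only at the exponent $p$: they have every Fourier type $r<p$ on every group. We do not decide whether, for a Banach space, the supremum of the admissible exponents can depend on the group.

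\section{Definitions and statements of the main results}

Banach spaces are complex and nonzero. The UMD constant $m_2(X)$ is the supremum of the norms on $L^2([0,1);X)$ of the sign changes $h_I\mapsto\pm h_I$ of the Haar system. We use that $m_2(\ell^r)<\infty$ for $1<r<\infty$; see \cite{HNVW}.

Until Section \ref{S:last}, all groups are abelian and discrete. A group $G$ carries counting measure, its dual $\wh G$ carries Haar probability measure, and
\[
\F_Gf(\xi)=\wh f(\xi)=\sum_{x\in G}f(x)\overline{\xi(x)}.
\]
Let $\varphi_p(G,X)$ be the best constant in
\[
\|\wh f\|_{L^{p'}(\wh G;X)}\le\varphi_p(G,X)\,\|f\|_{\ell^p(G;X)}
\]
for finitely supported $f$. If it is finite, $X$ has \emph{Fourier type $p$ with respect to $G$}. For an operator $T$ the definition is the same, with $T\wh f$ on the left. We write $\Z_m=\Z/m\Z$, and $\Z_m^{(\infty)}$ for the direct sum of countably many copies. Thus \eqref{eq:trig} is the case $G=\Z$ and \eqref{eq:walsh} is the case $G=\Z_2^{(\infty)}$.

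We put $G[d]=\{x\in G:dx=0\}$, and say that $G$ has \emph{bounded exponent} if $G=G[d]$ for some $d\ge2$. For $m\ge2$ let
\[
\rho_G(m)=\sup\{n\ge0:\ G\text{ has a subgroup isomorphic to }\Z_m^n\}\in[0,\infty].
\]

\subsection{Results}
The first theorem separates the dyadic model from the classical transform.

\begin{theorem}\label{T:walsh}
Let $1<p<2$. There is a separable UMD space that has Fourier type $p$ but not Walsh type $p$. There is a separable UMD space that has Walsh type $p$ but not Fourier type $p$.
\end{theorem}

It is a special case of the following classification.

\begin{theorem}\label{T:class}
Let $1<p<2$ and let $G,H$ be discrete abelian groups. Every Banach space of Fourier type $p$ with respect to $G$ has Fourier type $p$ with respect to $H$ if and only if both of the following hold.
\begin{enumerate}
\item[(A)] If $G$ has bounded exponent, then so does $H$.
\item[(B)] There is an integer $D\ge1$ such that, for all primes $q$ and integers $\ell\ge1$,
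\[
\rho_H(q^\ell)\le D\big(1+\rho_G(q^{\lceil\ell/D\rceil})\big).
\]
\end{enumerate}
If one of them fails, then for every $\eta>0$ there is a separable UMD space $X$ with $\varphi_p(G,X)\le1+\eta$ and $\varphi_p(H,X)=\infty$.
\end{theorem}

For example, an infinite group $G$ gives the classical notion exactly when $\rho_G(q)$ is bounded over all primes $q$. The notions given by $\Z$ and by the groups $\Z_q^{(\infty)}$, $q$ prime, are pairwise incomparable. Section \ref{S:last} extends the classification to locally compact groups.

For the main analytic tool, let $G,H$ be finite. A pair of integers $d\ge2$, $\Lambda\ge1$ is \emph{admissible for $G,H$} if
\[
H=H[d]\ \text{ and }\ |G[d]|\le\Lambda,\qquad\text{or}\qquad G=G[d]\ \text{ and }\ |H[d]|\le\Lambda.
\]

\begin{theorem}\label{T:mixed}
For $1<p<2$ there is $c_p>0$ with the following property. Let $(d,\Lambda)$ be admissible for $G,H$, let $|t|\le c_p/\log d$ and put $1/r=1/p+t$. Then $1<r<2$, and every $f:G\times H\to\C$ satisfies
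\[
\|\wh f\|_{L^{p'}(\wh G;L^{r'}(\wh H))}\le\Lambda^{2|t|}\,\|f\|_{\ell^p(G;\ell^r(H))}.
\]
\end{theorem}

The case $t\le0$ is classical \cite{BP}. For $t>0$ and $G=H$, the indicator of the diagonal shows that the best constant is at least $|H|^t$.

\begin{corollary}\label{C:op}
For $1<p<2$ there is $r\in(1,p)$ with the following property. Let $G,H$ be the groups $\Z$ and $\Z_2^{(\infty)}$, in either order. Then the operator $\F_H:\ell^r(H)\to L^{r'}(\wh H)$ has Fourier type $p$ with respect to $G$, but no Fourier type greater than $r$ with respect to $H$.
\end{corollary}

\section{First estimates}

The facts in this section are known, see \cite{And,GKKT}. We include the short proofs. By Minkowski's inequality, applied before and after the transform,
\begin{equation}\label{eq:sum}
\varphi_p\Big(G,\big({\textstyle\bigoplus_i}X_i\big)_{\ell^r}\Big)=\sup_i\varphi_p(G,X_i),\qquad p\le r\le p'.
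\end{equation}
Also $\varphi_p(G,\C)=1$. In the rest of this section we abbreviate $\varphi(G)=\varphi_p(G,X)$.

\begin{lemma}\label{L:groups}
\begin{enumerate}
\item[(i)] If $K$ is a subgroup of $G$, then $\varphi(K)\le\varphi(G)\le\varphi(K)\varphi(G/K)$. Moreover, $\varphi(G)$ is the supremum of $\varphi(K)$ over finitely generated subgroups $K$.
\item[(ii)] $\varphi(\Z^n)\le\varphi(\Z)$ for all $n$.
\item[(iii)] $\varphi(\Z)\le\liminf_{m\to\infty}\varphi(\Z_m)$, and $\varphi(\Z_m)\le2\varphi(\Z)$ for all $m$.
\end{enumerate}
In particular, $\varphi(\Z)\le\varphi(G)$ whenever $G$ does not have bounded exponent.
\end{lemma}

\begin{proof}
(i) Restriction $\wh G\to\wh K$ preserves Haar probability measure. This gives the first inequality and the last assertion. Now let $u$ run through representatives of $G/K$ and put $f_u(k)=f(u+k)$. For $\xi\in\wh G$ and $\omega\in K^\perp=\wh{G/K}$,
\[
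\wh f(\xi\omega)=\sum_u\overline{\omega(u)}\;\overline{\xi(u)}\,\wh{f_u}(\xi|_K).
\]
Integrating first in $\omega$ and then in $\xi$, and using Minkowski's inequality, we get
\[
\|\wh f\|_{p'}\le\varphi(G/K)\Big\|\Big(\sum_u\|\wh{f_u}\|_X^p\Big)^{1/p}\Big\|_{L^{p'}(\wh K)}\le\varphi(G/K)\varphi(K)\|f\|_p.
\]

(ii) We use high frequency modulation, as in \cite{Bou83,DP}. For large $N$, the map $x\mapsto\sum_jN^jx_j$ is injective on the support of $f$. The resulting function on $\Z$ has transform $\wh f(Nt,\dots,N^nt)$. For every continuous $\Phi$ on $\T^n$, the mean of $\Phi(Nt,\dots,N^nt)$ tends to the mean of $\Phi$, as one checks on characters. Take $\Phi=\|\wh f\|_X^{p'}$.

(iii) The first inequality follows from convergence of Riemann sums. For the second, let $k_m(t)=\sum_{|j|<m}(1-|j|/m)e^{ijt}$ be the Fej\'er kernel. The Fourier coefficients of $(1+e^{imt})k_m(t)$ equal $1$ on $[0,m]$. So if $P$ is an $X$-valued polynomial with frequencies in $[0,m]$, Jensen's inequality gives $\|P\|_X^{p'}\le2^{p'}k_m*\|P\|_X^{p'}$ pointwise. Average over the points $2\pi j/m$, $0\le j<m$, on which every translate of $k_m$ has mean $1$.
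\end{proof}

\section{Proof of the mixed norm inequality (Theorem \ref{T:mixed})}

Fix an admissible pair $(d,\Lambda)$ for $G,H$. We write $\pi_G,\pi_H$ for the projections of $G\times H$, and $k\cdot S=\{ks:s\in S\}$.

\head{Sets of large energy.}
The additive energy $E(A)$ of a finite set $A$ is the number of solutions of $z_1+z_2=z_3+z_4$ in $A$. If $|f|\le\mathbf 1_A$, then
\begin{equation}\label{eq:energy}
\|\wh f\|_4^4\le E(A)\le|A|^3.
\end{equation}
We use the Balog--Szemer\'edi--Gowers theorem in the following form \cite[Theorem 2.31]{TV}. There is an absolute constant $C_0\ge1$ such that, if $K\ge2$ and $A$ is a nonempty finite subset of an abelian group with $E(A)\ge|A|^3/K$, then there are finite sets $S,Y$ and an element $z$ with
\begin{equation}\label{eq:BSG}
\begin{gathered}
S+S\subset Y+S,\qquad |Y|\le K^{C_0},\qquad |S|\le K^{C_0}|A|,\\
|A\cap(z+S)|\ge K^{-C_0}|A|.
\end{gathered}
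\end{equation}
Put $L=C_0(2+2\log_2d)$.

\begin{lemma}\label{L:product}
Let $K\ge2$ and let $A\subset G\times H$ be nonempty with $E(A)\ge|A|^3/K$. Then there is $A'\subset A$ with
\[
|A'|\ge K^{-L}|A|,\qquad|\pi_GA'|\,|\pi_HA'|\le K^L\Lambda|A|.
\]
\end{lemma}

\begin{proof}
Take $S,Y,z$ from \eqref{eq:BSG} and let $A'=A\cap(z+S)$. We cover $d\cdot S$ using the binary expansion of $d$, an idea from \cite{Buk}. If $k\cdot S\subset Z+S$, then
\[
(2k)\cdot S\subset2\cdot Z+Y+S,\qquad(2k+1)\cdot S\subset2\cdot Z+Y+Y+S.
\]
By induction, $d\cdot S\subset Z+S$ for a set $Z$ with $|Z|\le|Y|^{2\log_2d}$. Hence
\[
|S+d\cdot S|\le|Z+Y+S|\le K^L|A|.
\]
Suppose that $H=H[d]$ and $|G[d]|\le\Lambda$; the other case is symmetric. Then $d\cdot S=(d\cdot\pi_GS)\times\{0\}$ has at least $|\pi_GS|/\Lambda$ elements. For each $y\in\pi_HS$, the set $S+d\cdot S$ contains a translate of $d\cdot S$ lying in $G\times\{y\}$. These translates are disjoint, so
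\[
|\pi_GA'|\,|\pi_HA'|\le|\pi_GS|\,|\pi_HS|\le\Lambda|S+d\cdot S|\le K^L\Lambda|A|.\qedhere
\]
\end{proof}

\head{A restricted estimate.}
A subset of a product of two measure spaces has \emph{shape} $(m,a)$ if its projection to the first factor has measure at most $m$ and each fibre of this projection has measure at most $a$. Put
\[
\theta=\frac1{12L+9},\qquad\alpha=\frac{3-\theta}4,\qquad\beta=\frac{3+\theta}4.
\]

\begin{lemma}\label{L:restricted}
Let $A\subset G\times H$ have shape $(m,a)$ and let $B\subset\wh G\times\wh H$ have shape $(n,b)$, where $m,a,n,b>0$. If $|f|\le\mathbf 1_A$ and $|g|\le\mathbf 1_B$, then
\[
\Big|\int\wh f\,g\Big|\le2\Lambda^\theta(mn)^\alpha(ab)^\beta.
\]
\end{lemma}

\begin{proof}
Let $P=(mnab)^{3/4}$ and $Q=\Lambda(mn)^{1/2}ab$, so that the claimed bound is $2P^{1-\theta}Q^\theta$. Let $K=(P/Q)^{4\theta}$. Then
\[
K^{-1/4}P=K^{3L+2}Q=P^{1-\theta}Q^\theta.
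\]
By \eqref{eq:energy} and H\"older's inequality, the integral is at most $P$ in modulus. This suffices if $K<2$, so assume $K\ge2$.

We remove subsets from $A$ successively. As long as the remaining set has energy greater than $(ma)^3/K$, its cardinality lies between $ma/K$ and $ma$, and Lemma \ref{L:product} applies to it. We obtain, and remove, a subset $A'$ with
\[
|A'|\ge K^{-L-1}ma,\qquad|\pi_GA'|\,|\pi_HA'|\le K^L\Lambda\,ma.
\]
Since $|\pi_GA'|\ge|A'|/a$, it follows that $|\pi_HA'|\le K^{2L+1}\Lambda a$. The process stops after at most $K^{L+1}$ steps. It yields a partition $A=A_0\cup A_1$ with
\[
E(A_0)\le(ma)^3/K,\qquad|\pi_HA_1|\le K^{3L+2}\Lambda a.
\]

Let $f_i=f\mathbf 1_{A_i}$. By \eqref{eq:energy} and H\"older's inequality, $|\int\wh{f_0}\,g|\le K^{-1/4}P$. For the other part, write
\[
\int\wh{f_1}\,g=\sum_{y\in\pi_HA_1}\int_{\wh G}\F_G[f_1(\cdot,y)](\xi)\Big(\int_{\wh H}g(\xi,\chi)\overline{\chi(y)}\,d\chi\Big)d\xi.
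\]
By Plancherel's theorem, the first factor has $L^2$ norm at most $m^{1/2}$. The second factor is bounded by $b$ and vanishes outside a set of measure at most $n$. Therefore
\[
\Big|\int\wh{f_1}\,g\Big|\le|\pi_HA_1|\,(mn)^{1/2}b\le K^{3L+2}Q.
\]
Adding the two bounds proves the lemma.
\end{proof}

\head{From sets to functions.}
For $u,v\in[\frac12,1]$, let $M(u,v)$ be the norm of the form $\int\wh f\,g$ on
\[
\ell^{1/u}\big(G;\ell^{1/v}(H)\big)\times L^{1/u}\big(\wh G;L^{1/v}(\wh H)\big).
\]
By duality, Theorem \ref{T:mixed} asserts that $M(1/p,1/p+t)\le\Lambda^{2|t|}$.

\begin{lemma}\label{L:strong}
$M(\alpha,\beta)\le\Lambda^\theta$.
\end{lemma}

\begin{proof}
Let $f$ have norm one. Order the points $x\in G$ by decreasing size of $\|f(x,\cdot)\|_{1/\beta}$. For each $x$, order the points $y\in H$ by decreasing size of $|f(x,y)|$. Consider the pairs $(x,y)$ where $x$ has position in $[2^i,2^{i+1})$ and $y$ has position in $[2^j,2^{j+1})$. They form a set of shape $(m,a)=(2^i,2^j)$, on which $|f|\le m^{-\alpha}a^{-\beta}$. Decompose $g$ in the same way, with shapes $(2^i/|G|,2^j/|H|)$. Applying Lemma \ref{L:restricted} to each pair of pieces gives
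\[
M(\alpha,\beta)\le2\Lambda^\theta(1+\log_2|G|)^2(1+\log_2|H|)^2.
\]
We remove the extra factors by the tensor power trick. The pair $(d,\Lambda^N)$ is admissible for $G^N,H^N$, and $\theta$ depends only on $d$. The form and the mixed norms are multiplicative on tensor powers. So the last estimate, applied to $f^{\otimes N}$ and $g^{\otimes N}$, gives
\[
M(\alpha,\beta)^N\le2\Lambda^{N\theta}(1+N\log_2|G|)^2(1+N\log_2|H|)^2.
\]
Take $N$th roots and let $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:mixed}]
By the Riesz--Thorin theorem for mixed norms \cite{BP}, $\log M$ is convex. The triangle inequality and Plancherel's theorem give $M\le1$ at $(1,1)$, $(1,\frac12)$ and $(\frac12,\frac12)$. Hence $M(u,v)\le1$ for $\frac12\le v\le u\le1$.

Put $\lambda_p=\min\{1/p-1/2,\,1-1/p\}\le1/4$ and let $|t|\le\lambda_p\theta/2$. Then $1<r<2$, and the case $t\le0$ has just been settled. For $t>0$, put $\lambda=2t/\theta\le\lambda_p$. Since $\beta-\alpha=\theta/2$,
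\[
(1/p,1/p+t)=\lambda(\alpha,\beta)+(1-\lambda)(\gamma,\gamma),\qquad\gamma=\frac{1/p-\lambda\alpha}{1-\lambda}.
\]
Here $|\gamma-1/p|\le\lambda$, so $\gamma\in[\frac12,1]$. Thus $M(1/p,1/p+t)\le\Lambda^{\lambda\theta}=\Lambda^{2t}$. Finally, $\theta\ge c/\log d$ with an absolute constant $c>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:op}]
Let $1/r=1/p+c_p/\log2$. For odd $m$, the pair $(2,1)$ is admissible for $\Z_m$ and $\Z_2^n$, in either order. Apply Theorem \ref{T:mixed} to a fixed finitely supported function and let $m\to\infty$. This proves the first assertion, with constant one.

For the second, let $f(y)=\delta_y\in\ell^r(H)$ on an interval or a subgroup of $H$ with $N$ elements, and $f=0$ elsewhere. Then $\|f\|_{\ell^s(H;\ell^r)}=N^{1/s}$. For every $\chi$, the image of $\wh f(\chi)$ under $\F_H$ is a translate of the corresponding Dirichlet kernel, whose $L^{r'}$ norm is at least $cN^{1/r}$. So Fourier type $s$ forces $s\le r$.
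\end{proof}

\section{The twisted space}\label{S:space}

In this section $H$ is finite, $0<\varepsilon\le2$, and $C$ denotes constants that depend only on $p$.

\begin{proposition}\label{P:space}
There is a finite dimensional Banach space $X=X(H,\varepsilon)$ such that
\begin{enumerate}
\item[(a)] $m_2(X)\le C$;
\item[(b)] $\varphi_p(G,X)\le(d\Lambda)^{C\varepsilon}$ whenever $G$ is finite and $(d,\Lambda)$ is admissible for $G,H$;
\item[(c)] $\varphi_p(H,X)\ge C^{-1}\varepsilon\log|H|$.
\end{enumerate}
\end{proposition}

\subsection{A commutator estimate}
All measure spaces in this section have finitely many points. For $1<r<\infty$, a scalar function $x$ and $z\in\C$, put
\[
x_z=x\Big(\frac{|x|}{\|x\|_r}\Big)^{rz},\qquad\Omega_rx=\frac{d}{dz}\Big|_{z=0}x_z=r\,x\log\frac{|x|}{\|x\|_r}.
\]
Both are taken to be zero where $x$ vanishes. The map $\Omega_r$ is not linear, but $\Omega_r(\lambda x)=\lambda\Omega_rx$ for $\lambda\in\C$. Define $r_t$ by $1/r_t=1/r+t$. As long as $1<r_t<\infty$,
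\begin{equation}\label{eq:iso}
\|x_z\|_{r_t}=\|x\|_r,\qquad t=\operatorname{Re}z.
\end{equation}
On a mixed norm space $L^a(L^r)$, these maps act in the inner variable, separately for each value of the outer variable. The next lemma is a case of the commutator theorem of \cite{RW}.

\begin{lemma}\label{L:comm}
Let $\sigma\in\{1,-1\}$, $\delta>0$ and $1\le a,b\le\infty$. Suppose that, for $t\in\{-\delta,0,\delta\}$, the exponents $r_t,s_{\sigma t}$ lie in $(1,\infty)$ and the linear map $U$ has norm at most $M$ from $L^a(L^{r_t})$ to $L^b(L^{s_{\sigma t}})$. Then
\[
\|U\Omega_rf-\sigma\,\Omega_sUf\|_{L^b(L^s)}\le\frac{2M}\delta\,\|f\|_{L^a(L^r)}.
\]
\end{lemma}

\begin{proof}
Let $f\in L^a(L^r)$ and $g\in L^{b'}(L^{s'})$ have norm one. Form $f_z$, $(Uf)_z$ and $g_z$ with the exponents $r$, $s$ and $s'$, respectively. The function
\[
\Phi(z)=\frac1z\int\big(U(f_z)-(Uf)_{\sigma z}\big)\,g_{-\sigma z}
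\]
is entire, and it is bounded on the strip $|\operatorname{Re}z|\le\delta$. The exponents $s_{\sigma t}$ and $(s')_{-\sigma t}$ are conjugate. So \eqref{eq:iso} and H\"older's inequality give $|\Phi|\le2M/\delta$ on the boundary of the strip. By the three lines theorem, the same bound holds for $\Phi(0)=\int(U\Omega_rf-\sigma\Omega_sUf)\,g$.
\end{proof}

\subsection{Construction of the norm}
Write $\Omega=\Omega_p$ on $\ell^p(H)$, and let $E=L^{p'}(\wh H)\oplus_2\ell^p(H)$. On the vector space $X=\C^{\wh H}\times\C^H$ define
\[
\Theta(w,x)=(w-\varepsilon\F_H\Omega x,\ x)\in E.
\]
Apply Lemma \ref{L:comm} to the summation map $\ell^1(\ell^r)\to\ell^r$, which is contractive for all $r$. For every finite sum this gives
\[
\Big\|\Omega\Big(\sum_ix_i\Big)-\sum_i\Omega x_i\Big\|_p\le C\sum_i\|x_i\|_p.
\]
Since $\F_H:\ell^p\to L^{p'}$ is contractive, we deduce $\|\Theta(\sum_iu_i)\|_E\le(1+C\varepsilon)\sum_i\|\Theta u_i\|_E$. Consequently
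\[
\|u\|_X=\inf\Big\{\sum_i\|\Theta u_i\|_E:\ u=\sum_iu_i\Big\},
\]
where the infimum is over finite decompositions, is a norm. It satisfies
\begin{equation}\label{eq:norm}
\|u\|_X\le\|\Theta u\|_E\le(1+C\varepsilon)\|u\|_X.
\end{equation}

\subsection{The upper bounds}
Let $U:L^a\to L^b$ be a scalar operator, extended coordinatewise to vector valued functions. For an $X$-valued function $f=(w,x)$, the definition of $\Theta$ gives
\[
\Theta(Uf)=U(\Theta f)+\varepsilon\big(\F_H(U\Omega x-\Omega Ux),\ 0\big).
\]
Let $\Gamma(U)$ be the best constant in
\[
\|\F_H(U\Omega x-\Omega Ux)\|_{L^b(L^{p'})}\le\Gamma(U)\,\|x\|_{L^a(\ell^p)}.
\]
By \eqref{eq:norm},
\begin{equation}\label{eq:transfer}
\|U\|_{L^a(X)\to L^b(X)}\le(1+C\varepsilon)\big(\|U\|_{L^a(E)\to L^b(E)}+\varepsilon\,\Gamma(U)\big).
\end{equation}

\begin{proof}[Proof of Proposition \ref{P:space}(a)]
This is the usual argument for the Kalton--Peck space; compare \cite{Kal}. Let $U$ be a sign change of the Haar system, acting on the dyadic step functions of a fixed generation. Its norm on $L^2(\ell^r)$ is at most $m_2(\ell^r)$. Lemma \ref{L:comm} with $\sigma=1$, followed by the contractivity of $\F_H$, gives $\Gamma(U)\le C$. Since also $m_2(E)\le C$, the claim follows from \eqref{eq:transfer}.
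\end{proof}

\begin{proof}[Proof of Proposition \ref{P:space}(b)]
Take $U=\F_G$, $a=p$ and $b=p'$. Let $x\in\ell^p(G;\ell^p(H))$, and write $\Omega'=\Omega_{p'}$ on $L^{p'}(\wh H)$. We compare both $\F_H\F_G\Omega x$ and $\F_H\Omega\F_Gx$ with $-\Omega'\F_H\F_Gx$.

First let $\delta=c_p/\log(d\Lambda)$. By Theorem \ref{T:mixed}, for $|t|\le\delta$ the operator $\F_H\F_G$ has norm at most $e^{2c_p}$ from $\ell^p(\ell^{p_t})$ to $L^{p'}(L^{(p_t)'})$. Since $(p_t)'=(p')_{-t}$, Lemma \ref{L:comm} with $\sigma=-1$ gives
\begin{equation}\label{eq:first}
\|\F_H\F_G\Omega x+\Omega'\F_H\F_Gx\|_{L^{p'}(L^{p'})}\le C\log(d\Lambda)\,\|x\|_{\ell^p(\ell^p)}.
\end{equation}
Next apply the same lemma to the scalar Hausdorff--Young inequality on $H$. For $y\in\ell^p(H)$ it gives $\|\F_H\Omega y+\Omega'\F_Hy\|_{p'}\le C\|y\|_p$. Insert $y=\F_Gx(\xi)$ and take the $L^{p'}$ norm in $\xi$. As $\varphi_p(G,\ell^p)=1$ by \eqref{eq:sum}, we obtain
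\begin{equation}\label{eq:second}
\|\F_H\Omega\F_Gx+\Omega'\F_H\F_Gx\|_{L^{p'}(L^{p'})}\le C\|x\|_{\ell^p(\ell^p)}.
\end{equation}
Taking the difference of the functions in \eqref{eq:first} and \eqref{eq:second}, and using $d\Lambda\ge2$, we find $\Gamma(\F_G)\le C\log(d\Lambda)$. Moreover $\varphi_p(G,E)=1$ by \eqref{eq:sum}. Hence \eqref{eq:transfer} gives
\[
\varphi_p(G,X)\le(1+C\varepsilon)\big(1+C\varepsilon\log(d\Lambda)\big),
\]
which is at most $(d\Lambda)^{C\varepsilon}$ after enlarging $C$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Proposition \ref{P:space}(c)]
Let $f(y)=(0,\delta_y)$ for $y\in H$. Since $\Omega\delta_y=0$, we have $\|f\|_{\ell^p(H;X)}\le|H|^{1/p}$. For $\chi\in\wh H$,
\[
\wh f(\chi)=(0,\overline\chi),\qquad\Omega\overline\chi=-(\log|H|)\,\overline\chi.
\]
The function $\F_H\overline\chi$ equals $|H|$ at one point of $\wh H$ and vanishes elsewhere, so its $L^{p'}$ norm is $|H|^{1/p}$. By \eqref{eq:norm}, for every $\chi$,
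\[
\|\wh f(\chi)\|_X\ge\frac{\varepsilon\log|H|}{1+C\varepsilon}\,|H|^{1/p}.\qedhere
\]
\end{proof}

\section{Proof of the classification (Theorems \ref{T:walsh} and \ref{T:class})}

\subsection{Necessity}
Let $C$ be the constant of Proposition \ref{P:space}, and let $0<\varepsilon_0\le1$. In both cases below, $X$ is the $\ell^2$ sum of a sequence of spaces from that proposition. It is separable, and it is a UMD space by (a) and Fubini's theorem. Its Fourier type constants are given by \eqref{eq:sum}.

\head{Failure of (A).}
Suppose that $G=G[d]$ and that $H$ does not have bounded exponent. Take the spaces $X_m=X(\Z_m,\varepsilon_0)$, $m\ge2$. Every finitely generated subgroup $F$ of $G$ is finite, and $(d,d)$ is admissible for $F,\Z_m$. Hence $\varphi_p(G,X)\le d^{2C\varepsilon_0}$. On the other hand, Lemma \ref{L:groups} and (c) give, for all $m$,
\[
\varphi_p(H,X)\ge\varphi_p(\Z,X)\ge\tfrac12\varphi_p(\Z_m,X_m)\ge\frac{\varepsilon_0\log m}{2C}.
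\]

\head{Failure of (B).}
For each $D\ge1$ choose $q$ and $\ell$ that violate (B). Put
\[
k=\lceil\ell/D\rceil,\qquad\rho=\rho_G(q^k),\qquad n=D(1+\rho),\qquad\kappa=(1+\rho)\,\ell\log q.
\]
Then $\rho$ is finite and $H$ contains a copy of $H_D=\Z_{q^\ell}^n$. Also $\log|H_D|=D\kappa$ and $\kappa\ge\log2$. Take $X_D=X(H_D,\varepsilon_0/\kappa)$. By (c),
\[
\varphi_p(H,X)\ge\varphi_p(H_D,X_D)\ge\varepsilon_0D/C\qquad\text{for all }D.
\]

Now let $\Z^a\times F$, with $F$ finite, be a finitely generated subgroup of $G$, and let $K=F[q^{k-1}]$. We apply (b) three times.
\begin{itemize}
\item If $k=1$, then $K$ is trivial. Otherwise $(d,\Lambda)=(q^{k-1},q^{(k-1)n})$ is admissible for $K,H_D$, and $\log(d\Lambda)\le2\kappa$ because $k-1\le\ell/D$. In both cases $\varphi_p(K,X_D)\le e^{2C\varepsilon_0}$.
\item The $q$-primary part of $F$ has at most $\rho$ cyclic summands of order at least $q^k$. So the $q$-primary part of $F/K\cong q^{k-1}F$ has at most $\rho$ nontrivial cyclic summands. Thus $(q^\ell,q^{\ell\rho})$ is admissible for $F/K,H_D$, and $\varphi_p(F/K,X_D)\le e^{C\varepsilon_0}$.
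\item The pair $(q^\ell,q^\ell)$ is admissible for $\Z_m,H_D$ for every $m$. By Lemma \ref{L:groups}(ii) and (iii), $\varphi_p(\Z^a,X_D)\le e^{2C\varepsilon_0}$.
\end{itemize}
Lemma \ref{L:groups}(i) now gives $\varphi_p(G,X)\le e^{5C\varepsilon_0}$.

In both cases $\varphi_p(H,X)=\infty$, and $\varphi_p(G,X)\le1+\eta$ once $\varepsilon_0$ is small enough.

\subsection{Sufficiency}
Assume (A) and (B), and let $X$ be any Banach space with $\varphi(G)=\varphi_p(G,X)<\infty$. There is a finite $B\ge\varphi(G)\ge1$ that bounds $\varphi$ on all cyclic subgroups of $H$ and on all its subgroups of the form $\Z^a$. Indeed, if $G$ does not have bounded exponent, Lemma \ref{L:groups} allows $B=2\varphi(G)$. Otherwise, by (A), these subgroups are finite and fall into finitely many isomorphism classes.

Let $\Z^a\times F$ be a finitely generated subgroup of $H$, with $F$ finite. Write $F=\bigoplus_{i\ge1}\Z_{m_i}$, where $m_{i+1}$ divides $m_i$ and $m_i=1$ for large $i$. For $j\ge1$, use the prime factorization to define
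\[
n_j=\prod_qq^{\lceil\ell_q/D\rceil},\qquad\text{where}\quad m_{D(j+1)}=\prod_qq^{\ell_q}.
\]
Whenever $\ell_q\ge1$ we have $\rho_H(q^{\ell_q})\ge D(j+1)$, so (B) gives $\rho_G(q^{\lceil\ell_q/D\rceil})\ge j$. Hence $G$ contains a copy of $\Z_{n_j}^j$ for each $j$. These copies generate a finite subgroup of $G$ whose $j$th largest invariant factor is divisible by $n_j$. It follows that $G$ contains a copy of $F_0=\bigoplus_j\Z_{n_j}$, and $\varphi(F_0)\le B$.

The group $F_1=\bigoplus_j\Z/n_j^D\Z$ has a chain of subgroups with $D$ successive quotients, each isomorphic to $F_0$. So $\varphi(F_1)\le B^D$ by Lemma \ref{L:groups}(i). For $D(j+1)\le i<D(j+2)$, the number $m_i$ divides $n_j^D$. Therefore $\bigoplus_{i\ge2D}\Z_{m_i}$ embeds in the direct sum of $D$ copies of $F_1$. There remain $2D-1$ cyclic summands and the factor $\Z^a$, so
\[
\varphi(\Z^a\times F)\le B^{2D+D^2}.
\]
This bound does not depend on the subgroup. Hence $\varphi(H)<\infty$, and Theorem \ref{T:class} is proved.\qed

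\begin{proof}[Proof of Theorem \ref{T:walsh}]
For $G=\Z$ and $H=\Z_2^{(\infty)}$, condition (B) fails, since $\rho_G(2)=0$ and $\rho_H(2)=\infty$. For $G=\Z_2^{(\infty)}$ and $H=\Z$, condition (A) fails. In both cases, Theorem \ref{T:class} provides the required space.
\end{proof}

\section{Locally compact groups and the endpoint}\label{S:last}

\head{Reduction to discrete groups.}
On a locally compact abelian group $G$, Fourier type is defined by the same inequality, with a Haar measure on $G$ and the Plancherel measure on $\wh G$. We use the following known facts, for fixed $X$ and $p$.
\begin{itemize}
\item The property holds for a product of two groups exactly when it holds for both factors. If $K$ is a compact open subgroup of $G$, it holds for $G$ exactly when it holds for $K$ and $G/K$. Necessity follows by testing on tensor products, on functions supported in $K$, and on functions constant on the cosets of $K$. Sufficiency is the argument of Lemma \ref{L:groups}(i). See also \cite{And}.
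\item It holds for $\R$ exactly when it holds for $\Z$ \cite{Kon}, and for a group exactly when it holds for the dual group \cite{HL}.
\end{itemize}
By the structure theorem, $G\cong\R^n\times G_1$, where $G_1$ has a compact open subgroup $K$. So $G$ defines the same class of spaces as the discrete group
\[
G^\flat=\Z^n\times\wh K\times G_1/K.
\]

\begin{corollary}
Let $1<p<2$ and let $G,H$ be locally compact abelian groups. Fourier type $p$ with respect to $G$ implies Fourier type $p$ with respect to $H$ if and only if $G^\flat,H^\flat$ satisfy \textup{(A)} and \textup{(B)}. In particular, the additive groups of two local fields define the same notion if and only if the fields have the same characteristic.
\end{corollary}

\begin{proof}
The first assertion is Theorem \ref{T:class}. For a local field of characteristic zero, $G^\flat$ can be taken to be $\Z$, $\Z^2$ or a finite power of a Pr\"ufer group. Each of these is infinite and has $\rho_{G^\flat}(q)$ bounded over the primes, so it gives the classical notion. In characteristic $q$, we can take $G^\flat=\Z_q^{(\infty)}$.
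\end{proof}

\head{The constant $1+\eta$.}
In general one cannot take $\eta=0$ in Theorem \ref{T:class}. The condition $\varphi_p(\Z_2,X)=1$ is Clarkson's inequality
\[
\Big(\frac{\|x+y\|^{p'}+\|x-y\|^{p'}}2\Big)^{1/p'}\le\big(\|x\|^p+\|y\|^p\big)^{1/p}.
\]
By Lemma \ref{L:groups}, it implies $\varphi_p(\Z_{2^n},X)=1$ for all $n$, and hence $\varphi_p(\Z,X)=1$. So the dyadic inequality \eqref{eq:walsh} with constant $1$ implies the classical inequality \eqref{eq:trig}, while no constant greater than $1$ suffices. It also follows that the second space in Theorem \ref{T:walsh} has no equivalent norm satisfying Clarkson's inequality with exponent $p$.

\head{Smaller exponents.}
Let $1<r<p$ and let $G$ be finite. By \eqref{eq:sum}, $\F_G$ is contractive from $\ell^r(\ell^s)$ to $L^{r'}(\ell^s)$ for all $s$ in a neighbourhood of $p$ that depends only on $p$ and $r$. Lemma \ref{L:comm} and \eqref{eq:transfer} then bound $\varphi_r(G,X(H,\varepsilon))$ in terms of $p$ and $r$ alone. By Lemma \ref{L:groups} and the reduction above, all the spaces constructed in this paper have Fourier type $r$ with respect to every locally compact abelian group.

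\end{document}
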